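\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\newtheorem{defin}[theor]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\EG}{\mathbb E_{\mathrm G}}
\newcommand{\Es}{\mathbb E_{\mathrm s}}
\newcommand{\nG}[1]{\|#1\|_{\mathrm G}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\mathfrak e}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Kc}{\mathcal K}
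\newcommand{\Vc}{\mathcal V}
\newcommand{\Mc}{\mathcal M}
\newcommand{\bk}{\mathbf k}
\newcommand{\bv}{\mathbf v}
\newcommand{\uu}{\mathfrak u}
\newcommand{\ww}{\mathfrak w}
\newcommand{\dd}{\mathrm d}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\av}[1]{\llbracket #1\rrbracket}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Relaxation on the timescale $N^2$]{Relaxation on the timescale $N^2$ for one-dimensional\\ mean-field particles with vanishing noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ classical particles on the circle with a smooth mean-field interaction, in the homogeneous phase. In one dimension the Lenard--Balescu operator vanishes, and it has been predicted since the 1960s that the velocity distribution relaxes only on the timescale $N^2$, through three-body collisions. We prove this prediction for equilibrium fluctuations, when Newton's equations are perturbed by a conservative noise of polynomially vanishing intensity that acts only on positions. For all times of order $N^2$, the fluctuation field converges to an Ornstein--Uhlenbeck process governed by an explicit linearized three-body collision operator. This operator does not depend on the noise and includes dynamical screening. The interaction is not assumed to be small. The proof expands the generator on polynomials of the fluctuation field and uses a family of approximate conservation laws that the noise is designed to respect.
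\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General overview}
We study Newton's equations for $N$ particles on the circle $\T=\R/2\pi\Z$ in the mean-field scaling,
\begin{equation}\label{eq:newton}
\dot x_j=v_j,\qquad \dot v_j=-\frac1N\sum_{l=1}^NV'(x_j-x_l),\qquad 1\le j\le N,
\end{equation}
where the potential $V(x)=\sum_{k\ne0}V_ke^{ikx}$ is smooth, real, even, and not identically zero. The Gibbs measure
\[\rho_N\,\propto\, e^{-H_N},\qquad H_N:=\frac12\sum_jv_j^2+\frac1{2N}\sum_{j,l}V(x_j-x_l),\]
is invariant. The temperature is set to $1$, since other values amount to rescaling $V$. Under $\rho_N$, the velocities are i.i.d.\ with density $M(v)=(2\pi)^{-1/2}e^{-v^2/2}$ and are independent of the positions. We assume that the system is strictly inside its homogeneous phase: there is $q>1$ such that
\begin{equation}\label{eq:H}
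\int_\T\varrho\log\varrho+\frac q2\iint_{\T^2}V(x-y)\varrho(x)\varrho(y)\,\ge\,0\qquad\text{for all probability densities $\varrho$},
\end{equation}
where $\T$ carries its normalized Lebesgue measure. This holds whenever $V_k\ge0$ for all $k$. For the Hamiltonian mean-field (HMF) model $V=-\beta\cos x$ with $\beta>0$, it holds in the whole subcritical range $\beta<2$.

For large $N$, the empirical measure follows the Vlasov equation~\cite{BH}, for which every spatially homogeneous distribution is stationary. Any evolution of such a state is therefore a finite-$N$ effect. In dimension $d\ge2$, it is expected to take place on the timescale $N$ and to be described by the Lenard--Balescu equation~\cite{Len,Bal}. In dimension one, two particles can only resonate if their velocities are equal, and the Lenard--Balescu operator is identically zero. This is known as \emph{kinetic blocking}. It was noticed by Eldridge and Feix~\cite{EF}, who conjectured that a nonzero collision term appears at order $N^{-2}$. The resulting relaxation time $N^2$ was observed numerically by Dawson~\cite{Daw}. For the HMF model, simulations first indicated $N^{1.7}$~\cite{YBBDR} and later $N^2$~\cite{RSAF}.

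A kinetic equation for this timescale was obtained formally by Fouvry, Bar-Or, and Chavanis~\cite{FBC} for the HMF model, and by Fouvry, Chavanis, and Pichon~\cite{FCP} for general potentials. To state it, set
\begin{gather*}
\Kc:=\{\bk\in(\Z\setminus\{0\})^3:k_1+k_2+k_3=0\},\\
C_\bk:=k_1V_{k_2}V_{k_3}+k_2V_{k_1}V_{k_3}+k_3V_{k_1}V_{k_2},
\end{gather*}
and denote by $g[\bv]:=\sum_{i=1}^3g(v_i)\prod_{j\ne i}(v_i-v_j)^{-1}$ the second divided difference of a function $g$ at $\bv\in\R^3$. After symmetrization, and in the time variable $\tau=t/N^2$, equation~(4) of~\cite{FCP} reads
\begin{equation}\label{eq:FCP}
\frac{\dd}{\dd\tau}\int_\R\phi f=-\frac\pi6\sum_{\bk\in\Kc}C_\bk^2\int_{\R^3}\delta(\bk\cdot\bv)\,\phi'[\bv]\,(\log f)'[\bv]\,\prod_{i=1}^3f(v_i)\,\dd\bv .
\end{equation}
Its derivation truncates the BBGKY hierarchy and neglects collective effects, which restricts it to weak interactions. The inclusion of those effects is raised as a problem in~\cite{FCP,FR}.

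The rigorous literature concerns much shorter times. Stable homogeneous states are known to persist up to a small power of $N$~\cite{CR}. The Lenard--Balescu operator was identified as the first correction to mean field for $t\ll\log N$ in~\cite{Due}, and near equilibrium for $t\sim N^r$ with small $r>0$ in~\cite{DSR}. The timescale $N$ has been reached for a tagged particle in two simplified models: a truncated hierarchy with a weak velocity diffusion~\cite{DLB}, and a bath of mutually non-interacting particles in dimension $d\ge4$~\cite{BLB}. We know of no result on the timescale $N^2$.

A standard way to obtain the ergodicity needed on long times is to add a weak conservative noise to the Hamiltonian dynamics, as in~\cite{OVY}. In a kinetically blocked system this creates a specific difficulty. Formally, a generic noise of intensity $\gamma$ acting on the positions broadens the two-body resonance and restores binary collisions at rate $\gamma/N$. These hide the three-body effect unless $\gamma\ll N^{-1}$, and so weak a noise is of no use in a perturbative argument. The noise must thus decorrelate the particles without lifting the blocking.

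In this work we construct such a noise. It is a Brownian motion of the positions, constrained to leave finitely many hydrodynamic fields unchanged. With intensity $\gamma=N^{-a}$, we prove that equilibrium fluctuations evolve exactly on the timescale $N^2$, and we identify their limit for all kinetic times. The limit involves the linearization of~\eqref{eq:FCP}, corrected by collective effects, and keeps no trace of the noise.

\subsection{Main results}
We first define the dynamics. Let $(h_n)_{n\ge0}$ be the orthonormal Hermite polynomials in $L^2(M)$, and let $P_n$ be the space of polynomials of degree at most $n$. Given integers $m,K\ge1$, let $(\theta_\alpha)_\alpha$ list the functions
\[\tfrac{\sqrt2}k\cos(kx)h_n(v),\qquad\tfrac{\sqrt2}k\sin(kx)h_n(v),\qquad1\le k\le K,\quad0\le n\le m,\]
and set $\Theta_\alpha:=N^{-1/2}\sum_j\theta_\alpha(x_j,v_j)$. These are the first $K$ Fourier modes of the density, of the momentum, and of the next velocity moments up to order $m$. Their Gram matrix $G_{\alpha\beta}:=\nabla_x\Theta_\alpha\cdot\nabla_x\Theta_\beta$ is close to the identity for typical configurations. Fix a smooth function $\vartheta:\R^+\to[0,1]$ equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac14,\infty)$, and set
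\[\sigma:=\vartheta(|G-\mathrm{Id}|^2)\,\varpi,\]
where $|\cdot|$ is the Hilbert--Schmidt norm and $\varpi$ is the orthogonal projection of $\R^N$ onto the orthogonal complement of the vectors $\nabla_x\Theta_\alpha$. The cut-off only serves to make $\sigma$ smooth. We consider the process $Z_t=(x(t),v(t))\in\T^N\times\R^N$ given by
\begin{equation}\label{eq:SDE}
\left\{\begin{array}{l}
\dd x=v\,\dd t+\gamma\big(\Div_x\sigma^2-\sigma^2\nabla_xH_N\big)\dd t+\sqrt{2\gamma}\,\sigma\,\dd B_t,\\[1mm]
\dd v=-\nabla_xH_N\,\dd t,
\end{array}\right.
\end{equation}
where $B$ is a Brownian motion in $\R^N$. For $\gamma=0$ this is~\eqref{eq:newton}. The velocities change only through the Newtonian forces, and $\rho_N$ is still invariant. The noise conserves each $\Theta_\alpha$, hence also the energy if $V$ is a trigonometric polynomial of degree at most $K$. Throughout, we choose
\begin{equation}\label{eq:param}
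\gamma=N^{-a}\quad\text{with}\quad0<a<\tfrac1{10},\qquad K=K_N=N^{o(1)},\qquad\sum_{|k|>K_N}|kV_k|=O(N^{-\infty}).
\end{equation}
Such a sequence $K_N$ exists because $V$ is smooth. For the HMF model one can take $K=1$.

We next define the limiting operator. Consider the dispersion function
\[\de_k(v):=1+V_k\,\chi(v-i0),\qquad\chi(z):=\int_\R\frac{M'(w)}{z-w}\,\dd w,\]
and, for polynomials $\phi,\psi$, the nonnegative symmetric form
\begin{equation}\label{eq:D}
\Dc(\phi,\psi):=\frac\pi6\sum_{\bk\in\Kc}C_\bk^2\int_{\R^3}\delta(\bk\cdot\bv)\,\phi'[\bv]\,\psi'[\bv]\,\prod_{i=1}^3\frac{M(v_i)}{|\de_{k_i}(v_i)|^2}\,\dd\bv.
\end{equation}
By Lemma~\ref{lem:form} below, this form is finite and closable in $L^2(M)$. We denote by $\Lc\ge0$ the self-adjoint operator associated with its closure. Its kernel is spanned by $1,v,v^2$.

Writing $\langle\phi\rangle:=\int_\R\phi M$, our main result describes the fluctuation field
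\[Y^N_\tau(\phi):=\frac1{\sqrt N}\sum_{j=1}^N\Big(\phi\big(v_j(N^2\tau)\big)-\langle\phi\rangle\Big),\qquad\tau\ge0.\]

\begin{theor}[Fluctuating three-body kinetic equation]\label{th:main}
Assume~\eqref{eq:H} and~\eqref{eq:param}, and start the dynamics~\eqref{eq:SDE} from $\rho_N$. There is a sequence $\bar m_N\uparrow\infty$ with the following property. If $m=m_N\to\infty$ with $m_N\le\bar m_N$, then $Y^N$ converges in law to the centered Gaussian process $Y$ with covariance
\begin{equation}\label{eq:cov}
\E\big[Y_\tau(\phi)Y_{\tau'}(\psi)\big]=\big\langle\phi\,e^{-|\tau-\tau'|\Lc}\psi\big\rangle-\langle\phi\rangle\langle\psi\rangle.
\end{equation}
The convergence holds for finite-dimensional distributions with test functions in $L^2(M)$, and locally uniformly in $\tau\in\R^+$ for any finite family of polynomial test functions.
\end{theor}

\begin{rem}
The limit is the stationary solution of $\dd Y=-\Lc Y\dd\tau+\sqrt{2\Lc}\,\dd\mathcal B$, with $\mathcal B$ a cylindrical Brownian motion in $L^2(M)$. If $\de_k$ is replaced by $1$ in~\eqref{eq:D}, then $\partial_\tau h=-\Lc h$ is exactly the linearization of~\eqref{eq:FCP} at $f=M(1+h)$. Collective effects thus contribute one screening factor for each colliding particle and leave the coupling $C_\bk$ unchanged.
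\end{rem}

As a consequence, we obtain the law of return to equilibrium for perturbations of the velocity distribution that have the size of thermal fluctuations.

\begin{cor}[Relaxation on the timescale $N^2$]\label{cor:relax}
Take the parameters as in Theorem~\ref{th:main}. Given $h\in L^\infty(\R)$ with $\langle h\rangle=0$, start~\eqref{eq:SDE} from the probability measure $\prod_j(1+N^{-1/2}h(v_j))\,\rho_N$, and let $f^N_t$ be the law of $v_1(t)$. If $t_N/N^2\to\tau\in[0,\infty)$, then for all $\phi\in L^2(M)$,
\[\sqrt N\int_\R\phi\,(f^N_{t_N}-M)\ \longrightarrow\ \langle\phi\,e^{-\tau\Lc}h\rangle.\]
In particular the perturbation is frozen for $t_N\ll N^2$. Moreover, as $\tau\uparrow\infty$, the limit $e^{-\tau\Lc}h$ converges in $L^2(M)$ to the projection of $h$ onto the span of $1,v,v^2$.
\end{cor}

We deduce both statements from the following result, in which the number $m$ of protected moments is fixed. The limit is then a Galerkin truncation of the kinetic equation.

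\begin{theor}[Fixed number of protected moments]\label{th:fixed}
Assume~\eqref{eq:H} and~\eqref{eq:param}, fix $m\ge1$, and start~\eqref{eq:SDE} from $\rho_N$. Let $\Lc_m$ be the operator on $P_{m+2}$ defined by $\langle\phi\,\Lc_m\psi\rangle=\Dc(\phi,\psi)$. Then $(Y^N(h_1),\ldots,Y^N(h_{m+2}))$ converges in law in $C(\R^+;\R^{m+2})$ to the centered Gaussian process whose covariance is~\eqref{eq:cov} with $\Lc_m$ in place of $\Lc$.
\end{theor}

\subsection{Limitations and possible extensions}
Our results do not cover the deterministic case $\gamma=0$. The exponent $\frac1{10}$ in~\eqref{eq:param} is not optimized, and the sequence $\bar m_N$ comes from a diagonal argument and is not explicit. We also remain in the regime of equilibrium fluctuations. In view of~\eqref{eq:D}, it is natural to expect that far from equilibrium the limit is~\eqref{eq:FCP} with each factor $f(v_i)$ divided by the squared modulus of the dispersion function of $f$. We prove only the linearized version of this statement.

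\subsection{Strategy and plan of the paper}
Set $\e:=N^{-1/2}$. We expand the generator of~\eqref{eq:SDE} in powers of $\e$ on polynomials of the phase-space fluctuation field, and we remove the successive terms by correctors. Higher-order expansions of functionals of the empirical measure, combined with the decay of the linearized mean-field flow, are used to obtain uniform-in-time estimates in~\cite{MM,DT,BD}. In our case the linearized flow conserves every function of the velocities, and the dynamics of interest only appears at order $\e^4$. The argument has three ingredients.

First, each observable $Y^N(\phi)$ with $\phi\in P_{m+2}$ can be corrected so that its Hamiltonian time derivative is $\e^2J+O(\e^3)$, with $J$ cubic in the fluctuation field. This is a normal form of the type used by Zakharov and Schulman~\cite{ZS} for wave systems with trivial resonances. The corrections only involve the velocities and the quantities $\Theta_\alpha$, so that they are exactly conserved by the noise. This is why the noise does not lift the blocking.

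Second, we prove a Boltzmann--Gibbs principle: on the timescale $N^2$, any polynomial can be replaced by its conditional expectation given the slow observables. The noise does not damp the modes $\Theta_\alpha$, but transport couples them to modes that it does damp. Velocity moments of degree larger than $m+2$ are averaged by the binary collisions that the noise restores for them.

Third, we decompose the current $J$ into a fluctuating and a dissipative part, as in Varadhan's non-gradient method~\cite{Var}; see also~\cite{LO} for a weak-coupling limit with conservative noise. The resulting Green--Kubo formula is computed by diagonalizing the linearized Vlasov operator. The higher-order terms of the expansion never need to be computed, as their averages follow from the invariance of $\rho_N$.

\subsubsection*{Plan of the paper}
Section~\ref{sec:prel} sets up the polynomial calculus. The three ingredients are developed in Sections~\ref{sec:normal}, \ref{sec:aver}, and~\ref{sec:GK}, and the main results are proved in Section~\ref{sec:concl}. Appendix~\ref{sec:app} contains the proofs of the more standard lemmas of Section~\ref{sec:prel}.

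\subsection{Notation}
Until the end of the proof of Theorem~\ref{th:fixed}, the integer $m\ge1$ and a time horizon $\tau_0>0$ are fixed, and $N$ is large.
\begin{enumerate}[---]
\item We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $N$, and $X\preceq Y$ if $X\lesssim N^\delta Y$ for every $\delta>0$. In particular $K\preceq1$.
\item We denote by $\E_N$ the expectation under $\rho_N$. For a function $F$ on phase space, $F=O(X)$ means that $\|F\|_{L^s(\rho_N)}\preceq X$ for all $s<\infty$.
\item For $f=f(x,v)$, we write $\langle f\rangle$ for its average over $\T\times\R$ with weight $M(v)$.
\item The generator of~\eqref{eq:SDE} is $L=A+\gamma S$, where
\[A:=v\cdot\nabla_x-\nabla_xH_N\cdot\nabla_v,\qquad SF:=e^{H_N}\Div_x\big(e^{-H_N}\sigma^2\nabla_xF\big),\]
and we set $\Gamma(F,F'):=\sigma\nabla_xF\cdot\sigma\nabla_xF'$. In $L^2(\rho_N)$, the operator $A$ is antisymmetric and $S$ is symmetric. If $F$ is a function of the velocities and of the $\Theta_\alpha$ only, then $SF=0$ and $\Gamma(F,\cdot)=0$.
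\item The \emph{reflection} is the map $(x,v)\mapsto(-x,v)$. It preserves $\rho_N$ and changes $A$ into $-A$.
\end{enumerate}

\section{Preliminary}\label{sec:prel}

\subsection{Polynomials of the fluctuation field}
We use test functions $f(x,v)$ that are finite sums of terms $e^{ikx}g(v)$, where $g$ is smooth and complex-valued and all its derivatives grow at most polynomially. Set
\[\mu(f):=\frac1N\sum_jf(x_j,v_j),\qquad\eta(f):=\e^{-1}\big(\mu(f)-\langle f\rangle\big),\qquad\eta_k(g):=\eta(e^{ikx}g).\]
Let $\Pc$ be the algebra of formal polynomials in the symbols $\eta(f)$, where $\eta(f)$ is linear in $f$ and $\eta(1)=0$. Each element of $\Pc$ defines a function on the $N$-particle phase space. For $\bk\in\Z^n$ we set $\eta_\bk(g_1\otimes\cdots\otimes g_n):=\prod_i\eta_{k_i}(g_i)$ and extend this by linearity.

Let $W$ be the truncated potential with coefficients $W_k:=V_k\mathbf 1_{|k|\le K}$. Testing~\eqref{eq:H} with $\varrho=1+\delta\cos(kx)$ for small $\delta$ gives $V_k\ge-1/q$. Hence the numbers $W_k$ stay in a fixed compact subset of $(-1,\infty)$. We let $\EG$ be the expectation for which $\eta$ is the centered Gaussian field with covariance
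\[\EG[\eta_k(g)\eta_l(h)]=\mathbf 1_{k+l=0}\,(g,h)_k,\qquad(g,h)_k:=\langle gh\rangle-c_k\langle g\rangle\langle h\rangle,\]
where $c_0:=1$ and $c_k:=W_k/(1+W_k)$ for $k\ne0$. This covariance is nondegenerate, so that $\nG p:=\EG[|p|^2]^{1/2}$ is a norm on $\Pc$. Wick products are denoted by $\wick{\cdot}$.

For $1\le|k|\le K$, let $\Pi_k$ be the orthogonal projection onto $P_m^\perp$ in $L^2(M)$, and let $\Pi_k:=\mathrm{Id}$ for other $k$. We call $\eta_k(g)$
\begin{enumerate}[---]
\item a \emph{zero mode} if $k=0$;
\item a \emph{protected mode} if $1\le|k|\le K$ and $g\in P_m$;
\item a \emph{free mode} if $k\ne0$ and $g=\Pi_kg$.
\end{enumerate}
These three families are independent under $\EG$, and protected modes are linear combinations of the $\Theta_\alpha$. The zero modes $\eta_0(\phi)$ with $\phi\in P_{m+2}$ are called \emph{slow}. We denote by $\E_0$ and $\Es$ the Gaussian conditional expectations given all zero modes and given the slow modes, respectively. Both map $\Pc$ into itself.

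Our correctors depend on $N$ and oscillate in velocity on the scale $\gamma$. We measure their size as follows.

\begin{defin}
An $N$-dependent function $g$ is \emph{admissible} if for every $j\ge0$ there is $s$ such that $|g^{(j)}(v)|\preceq\gamma^{-j}(1+|v|)^s$. An $N$-dependent polynomial $p\in\Pc$ has \emph{order $b$} if it is a finite linear combination of monomials $\prod_{i=1}^n\eta_{k_i}(g_i)$ with $n\lesssim1$, $|k_i|\lesssim K$, and uniformly admissible $g_i$, where the sum of the moduli of the coefficients is $\preceq\gamma^{-b}$.
\end{defin}

Orders add under products. They are preserved by Wick ordering, by $\E_0$ and $\Es$, and by the decomposition of each factor into the above types of modes. All estimates below are uniform over families of polynomials that have a given order uniformly.

The next lemma is a variant of the Laplace asymptotics of~\cite{BB}. It is proved in Appendix~\ref{sec:app}.

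\begin{lem}\label{lem:gibbs}
If $p$ has order $b$, then $p=O(\gamma^{-b})$. For $N$ large, $W$ satisfies~\eqref{eq:H} with some $q>1$. Finally, if $K$ is fixed and $V=W$, then $\E_N[p]\to\EG[p]$ for every fixed $p\in\Pc$.
\end{lem}

\subsection{Expansion of the generator}
Set $\Vc_kg:=vg+W_k\langle vg\rangle$, and define two derivations $A_0,A_1$ of $\Pc$ by
\begin{equation}\label{eq:A01}
A_0\eta_k(g):=ik\,\eta_k(\Vc_kg),\qquad A_1\eta_k(g):=\sum_{l\ne0}ilW_l\,\eta_l(1)\,\eta_{k-l}(g').
\end{equation}
Define $S_0$ and $\Gamma_0$ by
\[S_0\eta_k(g):=-k^2\eta_k(\Pi_kg),\qquad\Gamma_0(\eta_k(g),\eta_l(h)):=\mathbf 1_{k+l=0}\,k^2\langle\Pi_kg\,\Pi_kh\rangle,\]
together with the rules that $\Gamma_0$ is a derivation in each argument and that $S_0(pp')=pS_0p'+p'S_0p+2\Gamma_0(p,p')$. Thus $S_0$ is an Ornstein--Uhlenbeck operator in the free modes. It satisfies $\EG[pS_0p']=-\EG[\Gamma_0(p,p')]$.

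For $k\ne0$ we have $(\Vc_kg,h)_k=\langle vgh\rangle$, which is symmetric in $g,h$. Hence $A_0$ is antisymmetric for $\EG$. On Wick monomials,
\begin{equation}\label{eq:wick}
A_0\wick{\eta_\bk(f)}=i\wick{\eta_\bk(B_\bk f)},\qquad S_0\wick{\eta_\bk(f)}=-\sum_ik_i^2\wick{\eta_\bk(\Pi_{k_i}^{(i)}f)},\qquad B_\bk:=\sum_ik_i\Vc_{k_i}^{(i)},
\end{equation}
where the superscript indicates the variable on which an operator acts.

\begin{lem}\label{lem:exp}
There are linear operators $S_1,S_2$ on $\Pc$, depending only on $K,m$, such that for $p,p'$ of orders $b,b'$,
\begin{align*}
Ap&=A_0p+\e A_1p+O(N^{-\infty}),\\
Sp&=S_0p+\e S_1p+\e^2S_2p+O(\e^3\gamma^{-b}),\\
\Gamma(p,p')&=\Gamma_0(p,p')+O(\e\gamma^{-b-b'}).
\end{align*}
The first identity has no error term if $V=W$. The polynomials $A_0p,S_0p,S_1p,S_2p$ have order $b$, while $A_1p$ has order $b+1$ and $\Gamma_0(p,p')$ has order $b+b'$.
\end{lem}

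\begin{proof}
The force generated by $W$ at the point $x$ is $\e\sum_lilW_le^{-ilx}\eta_l(1)$. If $V=W$, we thus find
\[A\eta_k(g)=ik\,\eta_k(vg)+\sum_lilW_l\,\eta_l(1)\,\mu\big(e^{i(k-l)x}g'\big).\]
As $\mu=\langle\cdot\rangle+\e\eta$ and $\langle g'\rangle=\langle vg\rangle$, this equals $(A_0+\e A_1)\eta_k(g)$. In general, the force generated by $V-W$ is uniformly $O(N^{-\infty})$ by~\eqref{eq:param}, and the first identity follows.

We turn to $S$. The potential energy associated with $W$ is $\frac12\sum_kW_k|\eta_k(1)|^2$, which is a function of the $\Theta_\alpha$. Hence $\sigma\nabla_xH_N=O(N^{-\infty})$. The functions $\partial_x\theta_\alpha$ are orthonormal, so that
\[G_{\alpha\beta}=\delta_{\alpha\beta}+\e\,\eta(\partial_x\theta_\alpha\partial_x\theta_\beta).\]
By Lemma~\ref{lem:gibbs} and Markov's inequality, the event $|G-\mathrm{Id}|^2\ge\frac18$ has probability $O(N^{-\infty})$. All terms in the statement are bounded by a power of $N$ times a polynomial in $|v|$, so this event can be ignored. On its complement $\sigma=\varpi$, and
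\[\varpi\nabla_x\eta(f)=\nabla_x\eta(f)-\sum_\alpha\lambda_\alpha\nabla_x\Theta_\alpha,\qquad\lambda_\alpha:=\sum_\beta(G^{-1})_{\alpha\beta}\,\mu(\partial_x\theta_\beta\partial_xf).\]
We now use the identities
\[\nabla_x\eta(f)\cdot\nabla_x\eta(\tilde f)=\mu(\partial_xf\partial_x\tilde f),\qquad\Delta_x\eta(f)=\eta(\partial_x^2f),\qquad\nabla_x\mu(f)=\e\nabla_x\eta(f).\]
They give
\begin{align*}
\Gamma(\eta(f),\eta(\tilde f))&=\mu(\partial_xf\partial_x\tilde f)-\sum_\alpha\lambda_\alpha\,\mu(\partial_x\theta_\alpha\partial_x\tilde f),\\
S\eta(f)&=\eta(\partial_x^2f)-\sum_\alpha\lambda_\alpha\,\eta(\partial_x^2\theta_\alpha)-\sum_\alpha\nabla_x\lambda_\alpha\cdot\nabla_x\Theta_\alpha+O(N^{-\infty}),
\end{align*}
where the last sum is $\e$ times a polynomial in $G^{-1}$ and in empirical averages. Insert $\mu=\langle\cdot\rangle+\e\eta$ and the Neumann series for $G^{-1}$ up to order $\e^2$, whose remainder is $O(\e^3)$. At leading order, for $f=e^{ikx}g$, we have $f-\sum_\alpha\lambda_\alpha\theta_\alpha=e^{ikx}\Pi_kg$, which yields $S_0$ and $\Gamma_0$. No derivative in $v$ occurs, and derivatives in $x$ and sums over $\alpha$ only cost powers of $K\preceq1$. This proves the claims for linear polynomials, with an expansion of $\Gamma$ up to $O(\e^3)$. The general case follows from the chain rule for $S$ and $\Gamma$.
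\end{proof}

\begin{rem}[Frozen systems]\label{rem:frozen}
The objects $A_0,A_1,S_0,S_1,S_2,\EG$ depend only on $W,K,m$. To prove an exact identity between them, we may therefore fix $W,K,\gamma$ and all polynomials involved, consider the particle system with potential $W$, and let its number of particles tend to infinity. We call this the \emph{frozen system}. Lemmas~\ref{lem:gibbs} and~\ref{lem:exp} apply to it, with $A=A_0+\e A_1$ and $\E_N\to\EG$, and in it every fixed polynomial has order $0$.
\end{rem}

\subsection{The linearized Vlasov operator}
We need the classical diagonalization of the linearized Vlasov operator, see e.g.~\cite{Deg}, in the following form. A proof is given in Appendix~\ref{sec:app}. We write $\de_k^W$ and $C_\bk^W$ for the quantities $\de_k$ and $C_\bk$ associated with $W$.

\begin{lem}\label{lem:vlasov}
Let $k\ne0$. The functions $|\de_k|$ and $|\de^W_k|$ are bounded above and below on $\R$. The operator $\Vc_k$ is self-adjoint on $L^2(M)$ endowed with the equivalent scalar product $(g,\bar h)_k$. There is a unitary map $T_k$ from this space onto $L^2(M|\de_k^W|^{-2})$ such that
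\[T_k1=1,\qquad T_k\Vc_k=vT_k.\]
For polynomials $g,h$, for $j\ge0$ and $t\in\R$,
\begin{equation}\label{eq:damp}
|\langle h\,e^{it\Vc_k}g\rangle|\lesssim(1+|t|)^{-2},\qquad|\partial_v^je^{it\Vc_k}g(v)|\lesssim(1+|t|)^j(1+|v|)^{\deg g}.
\end{equation}
All these bounds are uniform in $k$ and $N$.
\end{lem}

Since $\Vc_k^n1$ is a monic real polynomial of degree $n$, the map $T_k=T_{-k}$ preserves each $P_n$ and acts on it by a real matrix that is bounded uniformly in $k$.

\subsection{Time averages}
For the process started from $\rho_N$ and a function $F$ on phase space, set
\[\av F:=\E\bigg[\sup_{\tau\le\tau_0}\Big|\int_0^\tau F(Z_{N^2s})\,\dd s\Big|^2\bigg]^{1/2}.\]
The following lemma rests on the usual forward-backward martingale decomposition, see e.g.~\cite{KLO}. The details are in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:time}
The process $Z$ is stationary. In particular $|\E_NF|\lesssim\av F\lesssim\|F\|_{L^2(\rho_N)}$. If $p$ has order $b$, then
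\begin{gather}
\E\Big[\sup_{t\le N^2\tau_0}|p(Z_t)|^2\Big]^{1/2}\preceq\gamma^{-b},\label{eq:sup}\\
\av{Sp}^2\lesssim\e^4\gamma^{-1}\E_N[\Gamma(p,\bar p)],\label{eq:KV}\\
\av{Ap}+\av{Sp}\preceq\e^2\gamma^{-b-1/2}.\label{eq:AS}
\end{gather}
\end{lem}

\subsection{The collision operator}
We finally collect the properties of the form~\eqref{eq:D}, again referring to Appendix~\ref{sec:app} for the proof.

\begin{lem}\label{lem:form}
For real polynomials $\phi$ we have $\Dc(\phi,\phi)\lesssim\langle|\phi'''|^2\rangle$. The form $\Dc$ is closable in $L^2(M)$, and $\ker\Lc=P_2$. For every polynomial $\phi$ and $\tau\ge0$, we have $e^{-\tau\Lc_m}\phi\to e^{-\tau\Lc}\phi$ in $L^2(M)$ as $m\uparrow\infty$.
\end{lem}

\section{Approximate conservation laws}\label{sec:normal}
In this section we express kinetic blocking as a family of approximate conservation laws, and we compute their currents on the three-body resonances. For $\bk\in\Kc$, set
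\[\kappa_\bk:=|\bk|\sum_{i<j}|V_{k_i}V_{k_j}|.\]
Any two entries of $\bk$ determine the third, so $\kappa_\bk$ decays faster than any power of $|\bk|$.

\begin{prop}\label{prop:normal}
Let $\phi\in P_{m+2}$ be real. There are real polynomials $Q,Q',J,J'\in\Pc$ of order $0$, depending only on $\phi$ and $W$, with the following properties.
\begin{enumerate}[(i)]
\item The polynomial $\tilde Y:=\eta_0(\phi)+\e Q+\e^2Q'$ involves only zero and protected modes, is invariant under reflection, and satisfies, identically in $\e$,
\begin{equation}\label{eq:cons}
(A_0+\e A_1)\tilde Y=\e^2J+\e^3J'.
\end{equation}
\item We have $J=\sum_{\bk\in\Kc}\eta_\bk(j_\bk)$, where the sum is finite and $j_\bk(\bv)$ is a polynomial of bounded degree, invariant under simultaneous permutations of $\bk$ and $\bv$. The polynomials
\[b_\bk:=-6i\,(T_{k_1}\otimes T_{k_2}\otimes T_{k_3})j_\bk\]
are real, satisfy $b_{-\bk}=-b_\bk$, and have coefficients of size $\lesssim\kappa_\bk$.
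\item On the plane $\bk\cdot\bv=0$, we have $b_\bk(\bv)=-C^W_\bk\,\phi'[\bv]$.
\end{enumerate}
\end{prop}

\begin{proof}
We treat all polynomials at once by means of the formal series
\[r_z(v):=(z-v)^{-1}=\sum_{n\ge0}v^nz^{-n-1},\]
on which linear maps act coefficient by coefficient. In this proof, $\chi(z):=-\langle vr_z\rangle$ and $\de_k(z):=1+W_k\chi(z)$ are also understood as formal series in $1/z$. The latter has constant term $1$, so it is invertible. By definition of $\Vc_k$,
\begin{equation}\label{eq:res}
(z-\Vc_k)r_z=\de_k(z).
\end{equation}

\step1 Solution of the two-body homological equation.\\
Define a linear map $\Psi_k=\Psi_{-k}$, from polynomials in one variable to symmetric polynomials in two variables, by
\[\Psi_kr_z:=W_k\,\de_k(z)^{-1}\,r_z\otimes r_z.\]
Then $\Psi_k(v^n)$ is real, has total degree at most $n-1$, and has coefficients of size $\lesssim|W_k|$. By~\eqref{eq:res},
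\[(\Vc_k^{(1)}-\Vc_k^{(2)})\Psi_kg=W_k\,(g\otimes1-1\otimes g)\]
for $g=r_z$, and thus for every polynomial $g$. Given a bounded family $(g_k)_k$ of real elements of $P_{m+1}$ with $g_{-k}=g_k$, set
\[Q[(g_k)_k]:=\frac12\sum_{k\ne0}\eta_{(k,-k)}(\Psi_kg_k).\]
This polynomial is real, has order $0$, involves only protected modes, and is invariant under reflection. The above identity yields
\begin{equation}\label{eq:homol}
A_0Q[(g_k)_k]=-\sum_{k\ne0}ikW_k\,\eta_k(1)\,\eta_{-k}(g_k).
\end{equation}

\step2 Proof of (i) and (ii).\\
Let $Q$ correspond to the constant family $g_k=\phi'$. By~\eqref{eq:A01} and~\eqref{eq:homol}, we have $A_0\eta_0(\phi)=0$ and $A_1\eta_0(\phi)+A_0Q=0$. At the next order,
\[A_1Q=\sum_{k,l\ne0}ilW_l\,\eta_l(1)\,\eta_{(k-l,-k)}(\partial_1\Psi_k\phi').\]
Let $J$ be the sum of the terms with $l\ne k$. To remove the other terms, write $\partial_1\Psi_k\phi'=\sum_{n\le m}v^n\otimes g_{k,n}$ with $g_{k,n}\in P_m$. The terms with $l=k$ add up to
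\[\sum_n\eta_0(v^n)\sum_{k\ne0}ikW_k\,\eta_k(1)\,\eta_{-k}(g_{k,n}).\]
By~\eqref{eq:homol}, this equals $-A_0Q'$ with $Q':=\sum_n\eta_0(v^n)\,Q[(g_{k,n})_k]$. Hence~(i) holds with $J':=A_1Q'$. In the variables $\bk=(l,k-l,-k)$, the kernel $j_\bk$ of $J$ is the average over the six permutations of
\begin{equation}\label{eq:jk}
ik_1W_{k_1}\,(\partial_1\Psi_{k_3}\phi')(v_2,v_3),
\end{equation}
and (ii) follows.

\step3 Proof of (iii).\\
The expression~\eqref{eq:jk} is linear in $\phi'$ and makes sense for polynomials of any degree, so we may take $\phi'=r_z$. Applying $T_k$ to~\eqref{eq:res}, and then using $\partial_vr_z=r_z^2=-\partial_zr_z$, we find
\[T_kr_z=\de_k(z)\,r_z,\qquad T_k(r_z^2)=\de_k(z)\,r_z^2-W_k\chi'(z)\,r_z.\]
With the abbreviations $r_i:=r_z(v_i)$, $W_{(i)}:=W_{k_i}$, and $\de_{(i)}:=\de_{k_i}(z)$, this gives
\[b_\bk=\sum_{\text{permutations}}k_1W_{(1)}W_{(3)}\,r_3\big(\de_{(2)}r_2^2-W_{(2)}\chi'(z)\,r_2\big).\]
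On the plane $\bk\cdot\bv=0$ we have $\sum_ik_i(z-v_i)=0$. Multiplying by $r_1r_2r_3$, we get
\[k_1r_2r_3+k_2r_1r_3+k_3r_1r_2=0.\]
The terms containing $\chi'$ are proportional to this sum and thus cancel. In the remaining terms, we group the two permutations with the same middle index. For middle index $2$, they contribute
\[W_{(1)}W_{(3)}\de_{(2)}\,r_2\,(k_1r_2r_3+k_3r_1r_2)=-k_2W_{(1)}W_{(3)}\big(1+W_{(2)}\chi(z)\big)\,r_1r_2r_3.\]
Summing over the middle index and using $k_1+k_2+k_3=0$, we obtain $b_\bk=-C^W_\bk r_1r_2r_3$. Since $r_z[\bv]=r_1r_2r_3$, this proves~(iii).
\end{proof}

\section{Averaging of fast variables}\label{sec:aver}
This section shows that only the slow modes survive on the timescale $N^2$. We begin with an algebraic form of hypocoercivity: together, $A_0$ and $S_0$ reach every polynomial that is centered given the zero modes.

\begin{lem}\label{lem:hypo}
There are linear maps $\uu,\ww:\Pc\to\Pc$ that preserve orders and satisfy
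\[p-\E_0p=A_0\uu p+S_0\ww p.\]
They map a Wick monomial to a combination of Wick monomials with the same wave numbers. If $p$ is a combination of cubic monomials with wave numbers $\bk\in\Kc$, $|\bk|\lesssim K$, then $\nG{\uu p}+\nG{\ww p}\preceq\nG p$.
\end{lem}

\begin{proof}
We first prove a lower bound on $B_\bk$ and then construct the two maps.

\step1 Proof that for $n\ge1$ and $\bk\in(\Z\setminus\{0\})^n$,
\begin{equation}\label{eq:obs}
|\bk|\,\|f\|\lesssim\|B_\bk f\|\lesssim|\bk|\,\|f\|\qquad\text{for all $f\in P_m^{\otimes n}$},
\end{equation}
with constants independent of $\bk$ and $N$.

The operator $B_\bk$ is the sum of the multiplication by $\sum_ik_iv_i$ and of terms that do not increase the total degree. By considering the homogeneous part of highest degree, we see that it is injective on polynomials. This remains true for any nonzero $\bk\in\R^n$ and any values of the parameters $W_{k_i}$. As $\bk/|\bk|$ and these parameters range in compact sets and $P_m^{\otimes n}$ is finite-dimensional, \eqref{eq:obs} follows.

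\step2 Construction of $\uu$ and $\ww$.\\
The space $\Pc$ is the direct sum of the spans of the following three kinds of Wick monomials, in which each factor is a zero, protected, or free mode.

(a) If $p$ contains only zero modes, then $\E_0p=p$, and we set $\uu p=\ww p=0$.

(b) If $p$ contains a free mode, then $\E_0p=0$. By~\eqref{eq:wick} we have $S_0p=-\nu p$, where $\nu\ge1$ is the sum of the squared wave numbers of the free factors. We set $\uu p:=0$ and $\ww p:=-p/\nu$.

(c) Otherwise, $p=F\wick{\eta_\bk(f)}$, where $F$ contains only zero modes, $n\ge1$, $1\le|k_i|\le K$, and $f\in P_m^{\otimes n}$. Again $\E_0p=0$. Let $\mathsf P$ be the orthogonal projection onto $P_m^{\otimes n}$ in $L^2(M^{\otimes n})$. It is also orthogonal for the tensor product of the forms $(\cdot,\cdot)_{k_i}$, for which $B_\bk$ is symmetric. By~\eqref{eq:obs}, the operator $\mathsf PB_\bk^2\mathsf P$ is thus invertible on $P_m^{\otimes n}$, with inverse of norm $\lesssim|\bk|^{-2}$. Set
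\[\tilde f:=-iB_\bk(\mathsf PB_\bk^2\mathsf P)^{-1}f,\qquad\uu p:=F\wick{\eta_\bk(\tilde f)}.\]
Then $\mathsf P(f-iB_\bk\tilde f)=0$, so that $p-A_0\uu p$ is a combination of monomials of kind~(b). We let $\ww p$ be its image under the map defined in~(b).

These formulas are multilinear and compatible with permutations of the factors, so they define linear maps. In~(c), the polynomials $\tilde f$ and $B_\bk\tilde f$ have bounded degree and norm $\lesssim\|f\|$. Hence orders are preserved. For the last claim, decompose $p$ according to the wave numbers and the types of its factors. This decomposition is orthogonal and has $\lesssim K^3\preceq1$ terms, and on each of them $\uu$ and $\ww$ are uniformly bounded for $\nG\cdot$.
\end{proof}

\begin{prop}[Boltzmann--Gibbs principle]\label{prop:BG}
If $p$ has order $b$, then
\begin{align}
\av{p-\E_0p}&\preceq\e\gamma^{-b-1},\label{eq:BG1}\\
\av{p-\Es p}&\preceq\e\gamma^{-b-2}.\label{eq:BG2}
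\end{align}
\end{prop}

\begin{proof}
Lemmas~\ref{lem:hypo} and~\ref{lem:exp} give $p-\E_0p=A\uu p+S\ww p+O(\e\gamma^{-b-1})$, so that~\eqref{eq:BG1} follows from~\eqref{eq:AS}. It remains to estimate $\E_0p-\Es p$.

Decompose each zero mode along $P_{m+2}$ and its orthogonal complement. Then $\E_0p-\Es p$ is a linear combination, with coefficients of total size $\preceq\gamma^{-b}$, of Wick monomials of the form
\[p_*:=\eta_0(\psi)F_*-\partial_\psi F_*.\]
Here $\psi$ is admissible and orthogonal to $P_{m+2}$, the polynomial $F_*$ has order $0$ and contains only zero modes, and $\partial_\psi$ is the derivation given by $\partial_\psi\eta_0(\phi)=\langle\psi\phi\rangle$. It suffices to prove that $\av{p_*}\preceq\e\gamma^{-2}$, which we do in two steps.

\step1 A quadratic corrector.\\
As $\langle\psi\rangle=0$, the equation $vg-g'=\psi$ has the solution
\[g(v)=\int_0^\infty\psi(v+s)e^{-vs-s^2/2}\dd s=-\int_0^\infty\psi(v-s)e^{vs-s^2/2}\dd s.\]
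Using the first formula for $v\ge0$ and the second for $v\le0$, we see that $g$ is admissible. An integration by parts gives $\langle g\phi'\rangle=\langle\psi\phi\rangle$ for all test functions $\phi$, so $g$ is orthogonal to $P_{m+1}$.

Fix $\ell\ge1$ with $V_\ell\ne0$. For $N$ large we have $\ell\le K$, and we set
\[\omega:=\frac{1+V_\ell}{i\ell V_\ell}\,\eta_\ell(g)\,\eta_{-\ell}(1).\]
In Wick's formula for $\EG[\omega A_1\eta_0(\phi)]$, only one pairing survives, since $\langle g\rangle=0$. As $(1,1)_\ell=(1+V_\ell)^{-1}$, it gives
\begin{equation}\label{eq:omega}
\EG[\omega\,A_1\eta_0(\phi)]=\langle g\phi'\rangle=\langle\psi\phi\rangle.
\end{equation}
Moreover, $A_0\omega$ is a multiple of $\eta_\ell(vg)\eta_{-\ell}(1)-\eta_\ell(g)\eta_{-\ell}(v)$. Both $g$ and $vg$ are orthogonal to $P_m$, and $m\ge1$. Each of the two terms is thus the product of a free mode and a protected mode, and $S_0A_0\omega=-\ell^2A_0\omega$.

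\step2 Conclusion.\\
The operators $A_0,S_0$ commute with multiplication by $F_*$. By Step~1 and Lemma~\ref{lem:exp},
\begin{equation}\label{eq:pss}
A(\omega F_*)+\ell^{-2}S(F_*A_0\omega)=\e p_{**}+O(\e^2),\qquad p_{**}:=A_1(\omega F_*)+\ell^{-2}S_1(F_*A_0\omega),
\end{equation}
where $p_{**}$ has order $1$. We compute $\E_0p_{**}$ in the frozen system of Remark~\ref{rem:frozen}. If $F$ is a polynomial in zero modes, then $SF=0$ and $AF=\e A_1F$. Multiply~\eqref{eq:pss} by $\e^{-1}F$, integrate by parts under $\rho_N$, and pass to the limit. We get
\[\EG[Fp_{**}]=-\EG[\omega F_*A_1F]=-\EG[F_*\,\partial_\psi F]=-\EG[Fp_*].\]
The second equality uses~\eqref{eq:omega} and the independence of zero and nonzero modes. The third is Gaussian integration by parts. Hence $\E_0p_{**}=-p_*$.

Back in the original system, \eqref{eq:pss} and~\eqref{eq:AS} give $\av{p_{**}}\preceq\e\gamma^{-1/2}$, while~\eqref{eq:BG1} gives $\av{p_{**}+p_*}\preceq\e\gamma^{-2}$. Thus $\av{p_*}\preceq\e\gamma^{-2}$.
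\end{proof}

\section{The three-body Green--Kubo formula}\label{sec:GK}
We now solve the Poisson equation for the cubic currents at the Gaussian level and identify the resulting transport coefficients. For $1\le\alpha\le m+2$, a superscript $\alpha$ indicates the objects of Proposition~\ref{prop:normal} associated with $\phi=h_\alpha$. We set $\Dc_{\alpha\beta}:=\Dc(h_\alpha,h_\beta)$.

\begin{prop}\label{prop:GK}
There are real polynomials $u^\alpha,w^\alpha$ of order $1$, which are combinations of cubic monomials with wave numbers in $\Kc$, such that
\begin{equation}\label{eq:poisson}
J^\alpha+(A_0+\gamma S_0)u^\alpha=S_0w^\alpha,\qquad\nG{w^\alpha}\preceq\gamma,
\end{equation}
and such that, as $N\uparrow\infty$,
\begin{equation}\label{eq:GK}
\EG[u^\alpha J^\beta]\to\Dc_{\alpha\beta},\qquad\gamma\,\EG[\Gamma_0(u^\alpha,u^\beta)]\to\Dc_{\alpha\beta}.
\end{equation}
\end{prop}

\begin{proof}
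For $\bk\in\Kc$, no two wave numbers are opposite. Monomials $\eta_\bk(f)$ thus coincide with their Wick products, and~\eqref{eq:wick} applies to them. The argument has three steps.

\step1 Construction of $u^\alpha$ and $w^\alpha$.\\
We omit the superscript. The idea is to solve the equation as if the noise damped all modes, and to control the error by Landau damping. Define
\begin{align*}
\xi(t)&:=\sum_{\bk\in\Kc}e^{-\gamma|\bk|^2t}\,\eta_\bk(e^{itB_\bk}j_\bk),\\
\zeta(t)&:=\sum_{\bk\in\Kc}e^{-\gamma|\bk|^2t}\sum_{i=1}^3k_i^2\,\eta_\bk\big((1-\Pi_{k_i}^{(i)})e^{itB_\bk}j_\bk\big),
\end{align*}
where $e^{itB_\bk}=\bigotimes_ie^{itk_i\Vc_{k_i}}$. By~\eqref{eq:wick},
\[\xi(0)=J,\qquad\xi'=(A_0+\gamma S_0)\xi-\gamma\zeta.\]
The maps $\xi$ and $(A_0+\gamma S_0)\xi$ are continuous for $\nG\cdot$, with norms $\lesssim e^{-\gamma t}$. Therefore
\[J+\int_0^\infty(A_0+\gamma S_0)\xi(t)\,\dd t=\gamma\int_0^\infty\zeta(t)\,\dd t.\]
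The operator $1-\Pi_{k_i}$ is either zero or the projection onto $P_m$. Applying the first bound of~\eqref{eq:damp} in the variable $v_i$ and unitarity in the other two, we get $\nG{\zeta(t)}\lesssim(1+t)^{-2}$.

Let $\bar u:=\int_0^\infty\xi(t)\,\dd t$, and let $u_0\in\Pc$ be a Riemann sum for the integral of $\xi$ over $[0,\gamma^{-1}\log^2N]$. If the mesh is fine enough, then
\[\nG{u_0-\bar u}\lesssim\gamma,\qquad\nG{R_0}\lesssim\gamma,\qquad\text{where }R_0:=J+(A_0+\gamma S_0)u_0.\]
By the second bound of~\eqref{eq:damp}, $\xi(t)$ has order $0$ uniformly on this time interval. Hence $u_0$ and $R_0$ have order $1$, regardless of the mesh. As $\E_0R_0=0$, Lemma~\ref{lem:hypo} shows that~\eqref{eq:poisson} holds with
\[u:=u_0-\uu R_0,\qquad w:=\ww R_0-\gamma\,\uu R_0,\]
and that $\nG{u-\bar u}\preceq\gamma$. Since $J$ and $\bar u$ are real, we may replace $u,w$ by their real parts.

\step2 Proof of the first limit in~\eqref{eq:GK}.\\
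Under $T_{k_1}\otimes T_{k_2}\otimes T_{k_3}$, the operator $B_\bk$ becomes multiplication by $\bk\cdot\bv$, and the kernel of $\bar u^\alpha$ becomes $\frac i6b_\bk^\alpha/(\gamma|\bk|^2-i\bk\cdot\bv)$. Set
\[M_\bk(\bv):=\prod_{i=1}^3M(v_i)\,|\de_{k_i}^W(v_i)|^{-2}.\]
Wick's formula for $\EG[\bar u^\alpha J^\beta]$ has six equal pairings. Using $b_{-\bk}=-b_\bk$, and then symmetrizing in $\bk\mapsto-\bk$, we obtain
\[\EG[\bar u^\alpha J^\beta]=\frac16\sum_{\bk\in\Kc}\int_{\R^3}\frac{b_\bk^\alpha b_\bk^\beta M_\bk}{\gamma|\bk|^2-i\bk\cdot\bv}\,\dd\bv
=\frac16\sum_{\bk\in\Kc}\int_\R\frac{\gamma|\bk|^2}{\gamma^2|\bk|^4+s^2}\,n_\bk^{\alpha\beta}(s)\,\dd s,\]
where
\[n_\bk^{\alpha\beta}(s):=\int_{\R^3}\delta(\bk\cdot\bv-s)\,b_\bk^\alpha b_\bk^\beta M_\bk\,\dd\bv.\]
By Proposition~\ref{prop:normal}(ii) and Lemma~\ref{lem:vlasov}, this function is continuous and $|n_\bk^{\alpha\beta}|\lesssim\kappa_\bk^2$, which is summable. For fixed $\bk$ and $N$ large we have $W_{k_i}=V_{k_i}$ for all $i$, so that $n_\bk^{\alpha\beta}$ no longer depends on $N$. By dominated convergence and Proposition~\ref{prop:normal}(iii),
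\[\EG[\bar u^\alpha J^\beta]\to\frac\pi6\sum_{\bk\in\Kc}n_\bk^{\alpha\beta}(0)=\Dc_{\alpha\beta}.\]
As $\nG{J^\beta}\lesssim1$ and $\nG{u^\alpha-\bar u^\alpha}\preceq\gamma$, the first limit follows.

\step3 Proof of the second limit in~\eqref{eq:GK}.\\
The same computation gives
\[\nG{\bar u^\alpha}^2=\frac16\sum_{\bk\in\Kc}\int_\R\frac{n_\bk^{\alpha\alpha}(s)}{\gamma^2|\bk|^4+s^2}\,\dd s\lesssim\gamma^{-1}.\]
Since $\nG{S_0w^\alpha}\lesssim K^2\nG{w^\alpha}\preceq\gamma$, we deduce $|\EG[u^\beta S_0w^\alpha]|\preceq\gamma^{1/2}$. Now test~\eqref{eq:poisson} with $u^\beta$ and symmetrize in $\alpha,\beta$. The terms with $A_0$ cancel by antisymmetry, and we are left with
\[2\gamma\,\EG[\Gamma_0(u^\alpha,u^\beta)]=\EG[u^\alpha J^\beta]+\EG[u^\beta J^\alpha]+o(1).\qedhere\]
\end{proof}

\section{Convergence of fluctuations}\label{sec:concl}
We can now prove the main results, beginning with the case of fixed $m$.

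\begin{proof}[Proof of Theorem~\ref{th:fixed}]
We use the perturbed test functions
\[U^\alpha:=\tilde Y^\alpha+\e^2u^\alpha,\qquad1\le\alpha\le m+2.\]
We fix $\alpha$ and omit it when possible. By~\eqref{eq:poisson} and Lemma~\ref{lem:exp},
\begin{equation}\label{eq:p1}
J+\e J'+Lu-Sw=\e p_1+\e^2S_2(\gamma u-w)+O(\e^3\gamma^{-1}),
\end{equation}
where $p_1:=J'+A_1u+S_1(\gamma u-w)$ has order $2$. The proof proceeds in four steps.

\step1 Proof that $\E_0p_1=0$.\\
We work in the frozen system. There, \eqref{eq:cons} reads $J+\e J'=\e^{-2}A\tilde Y$, and this function is odd under reflection. Consequently,
\begin{equation}\label{eq:odd}
\E_N[F\,(J+\e J')]=0\qquad\text{for every reflection-invariant polynomial $F$}.
\end{equation}
Let $F$ be a polynomial in zero modes. It is invariant under reflection, and it satisfies $SF=0$ and $AF=\e A_1F$. Multiplying~\eqref{eq:p1} by $\e^{-1}F$, integrating by parts, and passing to the limit, we find
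\[\EG[Fp_1]=-\EG[u\,A_1F].\]
In the nonzero modes, $u$ is cubic and $A_1F$ is quadratic. The right-hand side thus vanishes by parity, which proves the claim.

\step2 Identification of the drift.\\
Set $u_1:=-\uu p_1$ and $w_1:=\ww p_1$. These polynomials have order $2$, and $A_0u_1-S_0w_1=-p_1$ by Step~1 and Lemma~\ref{lem:hypo}. Combining this with~\eqref{eq:p1} and Lemma~\ref{lem:exp}, we get
\begin{equation}\label{eq:p2}
J+\e J'+Lu-Sw+\e(Au_1-Sw_1)=\e^2p_2+O(\e^3\gamma^{-2}),
\end{equation}
where $p_2:=S_2(\gamma u-w)+A_1u_1-S_1w_1$ has order $3$. We claim that
\begin{equation}\label{eq:drift}
\Es p_2=-\sum_{\beta=1}^{m+2}\EG[u^\alpha J^\beta]\,\eta_0(h_\beta).
\end{equation}
We work again in the frozen system. Given a polynomial $\Phi$ in $m+2$ variables, set $F:=\Phi(\tilde Y^1,\ldots,\tilde Y^{m+2})$. By Proposition~\ref{prop:normal}(i), this function is invariant under reflection and satisfies
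\[SF=0,\qquad AF=\e^2\sum_\beta(\partial_\beta\Phi)(\tilde Y^1,\ldots,\tilde Y^{m+2})\,(J^\beta+\e J'^\beta).\]
Multiply~\eqref{eq:p2} by $\e^{-2}F$ and integrate under $\rho_N$. By~\eqref{eq:odd}, the left-hand side reduces to $-\e^{-2}\E_N[(u+\e u_1)AF]$. In the limit, with $y:=(\eta_0(h_\beta))_\beta$, we obtain
\[\EG[\Phi(y)\,p_2]=-\sum_\beta\EG[\partial_\beta\Phi(y)]\,\EG[uJ^\beta]=-\sum_\beta\EG[\Phi(y)\,y_\beta]\,\EG[uJ^\beta].\]
Here we used that $y$ is a standard Gaussian vector, independent of $uJ^\beta$. This proves~\eqref{eq:drift}.

\step3 Proof that, in the original system,
\begin{gather}
\Big\llbracket N^2LU^\alpha+\sum_\beta\Dc_{\alpha\beta}\,\eta_0(h_\beta)\Big\rrbracket\to0,\label{eq:lim1}\\
\av{N^2\gamma\,\Gamma(U^\alpha,U^\beta)-\Dc_{\alpha\beta}}\to0.\label{eq:lim2}
\end{gather}
Recall that $N^2=\e^{-4}$ and $S\tilde Y=0$. From~\eqref{eq:cons}, Lemma~\ref{lem:exp}, and~\eqref{eq:p2}, we get
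\[N^2LU=p_2+\e^{-2}Sw-\e^{-1}(Au_1-Sw_1)+O(\e\gamma^{-2}).\]
By~\eqref{eq:BG2} and~\eqref{eq:AS},
\[\av{p_2-\Es p_2}\preceq\e\gamma^{-5},\qquad\av{\e^{-1}(Au_1-Sw_1)}\preceq\e\gamma^{-5/2}.\]
For the term with $w$, note that $\Gamma_0(w,w)$ has order $2$ and contains no zero mode. Hence
\[\E_0\Gamma_0(w,w)=-\EG[wS_0w]\lesssim K^2\nG w^2\preceq\gamma^2.\]
Lemma~\ref{lem:exp} and~\eqref{eq:BG1} then give $\E_N[\Gamma(w,w)]\preceq\gamma^2+\e\gamma^{-3}$. By~\eqref{eq:KV},
\[\av{\e^{-2}Sw}^2\preceq\gamma+\e\gamma^{-4}.\]
As $\e=N^{-1/2}$ and $\gamma=N^{-a}$ with $0<a<\frac1{10}$, all these errors are bounded by a negative power of $N$. Together with~\eqref{eq:drift} and~\eqref{eq:GK}, this proves~\eqref{eq:lim1}.

Next, since $\Gamma(\tilde Y^\alpha,\cdot)=0$, we have
\[N^2\gamma\,\Gamma(U^\alpha,U^\beta)=\gamma\,\Gamma(u^\alpha,u^\beta)=\gamma\,\Gamma_0(u^\alpha,u^\beta)+O(\e\gamma^{-1}).\]
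The polynomial $\gamma\Gamma_0(u^\alpha,u^\beta)$ has order $1$ and contains no zero mode. By~\eqref{eq:BG1}, it can be replaced by its Gaussian mean up to an error $\preceq\e\gamma^{-2}$, and~\eqref{eq:lim2} follows from~\eqref{eq:GK}.

\step4 Conclusion.\\
By It\^o's formula,
\[\Mc^\alpha_\tau:=U^\alpha(Z_{N^2\tau})-U^\alpha(Z_0)-\int_0^\tau N^2LU^\alpha(Z_{N^2s})\,\dd s\]
defines continuous square-integrable martingales. The bracket of $\Mc^\alpha$ and $\Mc^\beta$ at time $\tau$ is
\[2\int_0^\tau N^2\gamma\,\Gamma(U^\alpha,U^\beta)(Z_{N^2s})\,\dd s,\]
which converges in probability to $2\tau\Dc_{\alpha\beta}$ by~\eqref{eq:lim2}. The martingale central limit theorem~\cite[Theorem~7.1.4]{EK} states that continuous martingales started at $0$ whose brackets converge in probability to $\tau\Sigma$, for a deterministic matrix $\Sigma$, converge in law to a Brownian motion with covariance $\Sigma$. It applies here with $\Sigma=2(\Dc_{\alpha\beta})$. It still applies after weighting the initial law by a uniformly bounded density. The limiting Brownian motion is thus independent of the limit of $(Y_0^N(h_\alpha))_\alpha$, which is a standard Gaussian vector by the central limit theorem.

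By~\eqref{eq:sup}, the difference $U^\alpha(Z_{N^2\tau})-Y_\tau^N(h_\alpha)$ tends to $0$ in $L^2$, uniformly in $\tau\le\tau_0$. With~\eqref{eq:lim1}, we obtain
\[Y^N_\tau(h_\alpha)=Y^N_0(h_\alpha)-\sum_\beta\Dc_{\alpha\beta}\int_0^\tau Y^N_s(h_\beta)\,\dd s+\Mc^\alpha_\tau+o(1),\]
where the supremum of the error over $[0,\tau_0]$ tends to $0$ in $L^2$. The solution of this linear integral equation depends continuously on its data for the uniform topology. The process therefore converges in law to the stationary Ornstein--Uhlenbeck process with drift matrix $-(\Dc_{\alpha\beta})$ and standard Gaussian marginals. This process has the stated covariance, and $\tau_0$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\mathbf Y^{N,m}$ be the process $(Y^N(h_1),\ldots,Y^N(h_{m+2}),0,0,\ldots)$ for the dynamics with parameter $m$, and let $\mathbf Y^m$ be its limit in Theorem~\ref{th:fixed}. We view both in the Polish space $C(\R^+;\R^{\mathbb N})$ and fix a distance that metrizes convergence in law on it.

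By Lemma~\ref{lem:form}, the covariance of $\mathbf Y^m$ converges to that of $\mathbf Y:=(Y(h_\alpha))_{\alpha\ge1}$. The increment of the coordinate $\alpha$ of $\mathbf Y^m$ over a time interval of length $s$ is Gaussian with variance at most $2s\,\Dc(h_\alpha,h_\alpha)$, uniformly in $m$. Kolmogorov's criterion gives tightness, so $\mathbf Y^m\to\mathbf Y$ in law.

Choose an increasing sequence $(N_m)_m$ such that the laws of $\mathbf Y^{N,m}$ and $\mathbf Y^m$ are at distance at most $1/m$ for $N\ge N_m$, and set $\bar m_N:=\max\{m:N_m\le N\}$. If $m_N\to\infty$ and $m_N\le\bar m_N$, then $\mathbf Y^{N,m_N}\to\mathbf Y$ in law. This is the claim for polynomial test functions. By stationarity, $\E[|Y^N_\tau(\phi)|^2]\le\langle|\phi|^2\rangle$ for all $N,\tau$, and the same bound holds for $Y$. The convergence of finite-dimensional distributions thus extends to $L^2(M)$ by density.
\end{proof}

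\begin{proof}[Proof of Corollary~\ref{cor:relax}]
Set $\tau_N:=t_N/N^2$ and $R_N:=\prod_j(1+\e h(v_j(0)))$. By exchangeability,
\[\sqrt N\int_\R\phi\,(f^N_{t_N}-M)=\E[R_N\,Y^N_{\tau_N}(\phi)],\]
where the expectation refers to the stationary process. As $h$ is bounded and centered, $R_N$ is bounded in $L^4$, and $\log R_N-Y_0^N(h)\to-\frac12\langle h^2\rangle$ in probability. By Theorem~\ref{th:main} and the above density argument, $(Y_0^N(h),Y_{\tau_N}^N(\phi))$ converges in law to $(Y_0(h),Y_\tau(\phi))$. The product $R_NY^N_{\tau_N}(\phi)$ is bounded in $L^{4/3}$, so its expectation converges to
\[\E\big[e^{Y_0(h)-\langle h^2\rangle/2}\,Y_\tau(\phi)\big]=\langle\phi\,e^{-\tau\Lc}h\rangle.\]
The behavior as $\tau\uparrow\infty$ follows from the spectral theorem and from $\ker\Lc=P_2$.
\end{proof}

\appendix
\section{Proof of preliminary results}\label{sec:app}

\subsection{Proof of Lemma~\ref{lem:gibbs}}
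Write $\mathcal H(\varrho):=\int\varrho\log\varrho$ and $\hat\varrho_k:=\int e^{ikx}\varrho$, and fix $1<q_3<q_2<q_1<q$. Pinsker's inequality gives $|\hat\varrho_k|^2\le2\mathcal H(\varrho)$ for $k\ne0$. It follows that the truncation of $V$ at level $K_0$ satisfies~\eqref{eq:H} with constant $q_1$ as soon as
\[s_0:=\sum_{|k|>K_0}|V_k|\le\frac1{q_1}-\frac1q.\]
This proves the claim about $W$.

Let $\E_\otimes$ and $\mathbb P_\otimes$ refer to i.i.d.\ particles with law $\dd x\otimes M$. The density of $\rho_N$ with respect to this product measure is proportional to $\exp(-\frac12\sum_kV_k|\eta_k(1)|^2)$. By Jensen's inequality, the normalizing constant is at least $e^{-V(0)/2}$. We show that this density is bounded in $L^{q_3}$.

Fix $K_0$ as above, and set $X:=(\eta_k(1))_{1\le k\le K_0}$ and $\mathcal E(X):=-\sum_{k=1}^{K_0}V_k|X_k|^2$. For a closed convex set $\mathcal C$, the Chernoff--Csisz\'ar bound~\cite{Csi} states that
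\[\mathbb P_\otimes[X\in\mathcal C]\le\exp\Big(-\inf\big\{N\mathcal H(\varrho):(\sqrt N\hat\varrho_k)_{1\le k\le K_0}\in\mathcal C\big\}\Big).\]
For $X'=(\sqrt N\hat\varrho_k)_k$, the quantity $N\mathcal H(\varrho)$ is at least $q_1\mathcal E(X')$ and at least $|X'|^2/(2K_0)$. It is therefore at least $q_2\mathcal E(X')+c|X'|^2$ for some $c>0$. On a unit cube at distance $r$ from the origin, the oscillation of $\mathcal E$ is $\lesssim1+r$. Summing over a tiling by unit cubes, we obtain $\E_\otimes[e^{q_2\mathcal E(X)}]\lesssim1$.

For the remaining modes, Jensen's and Hoeffding's inequalities give
\[\E_\otimes\Big[\exp\Big(\lambda\sum_{|k|>K_0}|V_k||\eta_k(1)|^2\Big)\Big]\le\sup_{k\ne0}\E_\otimes\big[e^{\lambda s_0|\eta_k(1)|^2}\big]\lesssim1,\]
provided that $\lambda s_0$ is small enough. We use H\"older's inequality, for which $\lambda$ only depends on $q_2,q_3$, and we take $K_0$ large. This yields the bound in $L^{q_3}$.

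Under $\E_\otimes$, the Marcinkiewicz--Zygmund inequality gives $\|\eta(f)\|_{L^s}\lesssim_s\langle|f|^s\rangle^{1/s}$ for $s\ge2$. The estimate $p=O(\gamma^{-b})$ then follows from H\"older's inequality.

Finally, let $K$ be fixed and $V=W$. By the central limit theorem and uniform integrability, $\E_N[p]$ converges to the expectation of $p$ under the limiting Gaussian field of the product measure, tilted by $\exp(-\sum_{k=1}^KW_k|\eta_k(1)|^2)$. The tilt only changes the variance of each $\eta_k(1)$ from $1$ to $(1+W_k)^{-1}$, and thus produces $\EG$.\qed

\subsection{Proof of Lemma~\ref{lem:vlasov}}
The boundary value $\chi(\cdot-i0)$ is the Fourier transform of a rapidly decaying function supported on a half-line. It is thus smooth, has bounded derivatives, and vanishes at infinity. Its imaginary part $\pi M'$ vanishes only at $v=0$, where $\chi=1$. Hence $1+w\chi(v-i0)\ne0$ for all $w>-1$ and $v\in\R$. By compactness, its modulus is bounded above and below, uniformly for $w$ in a compact subset of $(-1,\infty)$. In particular, the functions $M|\de_k^W|^{-2}$ form a bounded family in the Schwartz class.

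The operator $\Vc_k$ is symmetric for $(\cdot,\cdot)_k$ and is a bounded perturbation of the multiplication by $v$. Thus $z-\Vc_k$ is onto for $|\operatorname{Im}z|$ large, and $\Vc_k$ is self-adjoint. The vector $1$ is cyclic since polynomials are dense in $L^2(M)$. To compute its spectral measure, take $z\notin\R$ and set $r_z:=(z-v)^{-1}$ and $R(z):=\langle r_z\rangle$. We have
\[(z-\Vc_k)r_z=1+W_k\chi(z)=1+W_k-W_kzR(z),\]
which is nonzero as $z$ is not an eigenvalue. Therefore
\[\big((z-\Vc_k)^{-1}1,1\big)_k=\frac{R(z)}{(1+W_k)(1+W_k-W_kzR(z))}.\]
This function extends continuously to the real axis from below. As $\operatorname{Im}R(v-i0)=\pi M(v)$, its imaginary part there is $\pi M(v)|\de_k^W(v)|^{-2}$. The spectral measure of $1$ is thus $M|\de_k^W|^{-2}\dd v$, and the spectral theorem provides $T_k$.

For polynomials $g,h$, set $g_t:=e^{it\Vc_k}g$ and $\tilde h:=h+W_k\langle h\rangle$. Then
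\[\langle hg_t\rangle=(g_t,\tilde h)_k=\int_\R e^{itv}\,(T_kg)(T_k\tilde h)\,M|\de_k^W|^{-2}\,\dd v.\]
This is the Fourier transform of a Schwartz function, which gives the first bound in~\eqref{eq:damp}. The second one follows from the first and from Duhamel's formula,
\[g_t(v)=e^{itv}g(v)+iW_k\int_0^te^{i(t-s)v}\langle vg_s\rangle\,\dd s.\]
This completes the proof.\qed

\subsection{Proof of Lemma~\ref{lem:time}}
The coefficients of~\eqref{eq:SDE} are smooth, the positions lie in a compact set, and $|\dot v_j|\le\|V'\|_{L^\infty}$. The process is thus globally defined, and its semigroup preserves $C_c^\infty$. The same is true for the diffusion with generator $L^*:=-A+\gamma S$. For $F,F'\in C^\infty_c$, the function $s\mapsto\E_N[(e^{sL^*}F)(e^{(t-s)L}F')]$ has zero derivative, so the two semigroups are adjoint in $L^2(\rho_N)$. Hence $\rho_N$ is invariant, and the time reversal of the stationary process has generator $L^*$.

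We may assume that $p$ is real. As $\e\le\gamma$, Lemmas~\ref{lem:gibbs} and~\ref{lem:exp} show that $p$, $Lp$, and $\Gamma(p,p)^{1/2}$ are all $O(\gamma^{-b})$. By It\^o's formula and the Burkholder--Davis--Gundy inequality, $\sup_{t\le1}|p(Z_t)|$ has $L^s$ norm $\preceq\gamma^{-b}$ for all $s<\infty$. Covering $[0,N^2\tau_0]$ by unit intervals costs a factor $\lesssim N^{2/s}$. As $s$ is arbitrary, \eqref{eq:sup} follows.

Set $T:=N^2\tau_0$. Let $\Mc$ and $\Mc^*$ be the martingale parts of $p(Z_t)$ and $p(Z_{T-t})$ in their respective filtrations. Both have variance $2\gamma T\,\E_N[\Gamma(p,p)]$ at time $T$. Adding the two It\^o formulas, we get
\[-2\gamma\int_0^tSp(Z_s)\,\dd s=\Mc_t+\Mc_T^*-\Mc^*_{T-t}.\]
Doob's inequality yields~\eqref{eq:KV}, and thus the bound on $\av{Sp}$ in~\eqref{eq:AS}. The bound on $\av{Ap}$ follows from~\eqref{eq:sup}, Doob's inequality, and the identity
\[\int_0^tAp(Z_s)\,\dd s=p(Z_t)-p(Z_0)-\Mc_t-\gamma\int_0^tSp(Z_s)\,\dd s.\]
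This completes the proof.\qed

\subsection{Proof of Lemma~\ref{lem:form}}
Parametrize the plane $\bk\cdot\bv=0$ by $\bv=(y,\,y-k_3s,\,y+k_2s)$ with $(y,s)\in\R^2$. Then $\delta(\bk\cdot\bv)\,\dd\bv=\dd y\,\dd s$, any two coordinates of $\bv$ differ by at least $|s|$, and
\begin{equation}\label{eq:dd}
\phi'[\bv]=-\frac{k_1\phi'(v_1)+k_2\phi'(v_2)+k_3\phi'(v_3)}{k_1k_2k_3\,s^2}.
\end{equation}
By the Hermite--Genocchi formula, $2\phi'[\bv]$ is an average of $\phi'''(y')$ over convex combinations $y'$ of $v_1,v_2,v_3$. For such $y'$ we have $|y'|\le\max_i|v_i|$, hence $|\bv|^2\ge|y'|^2+s^2/2$. For fixed convex weights and fixed $s$, the change of variables $y\mapsto y'$ is a translation. With the lower bound on $|\de_k|$ and $\sum_\bk C_\bk^2<\infty$, this gives $\Dc(\phi,\phi)\lesssim\langle|\phi'''|^2\rangle$.

If polynomials $\phi_n$ converge to $\phi$ in $L^2(M)$, then the right-hand side of~\eqref{eq:dd} for $\phi_n$ converges to that for $\phi$ in the sense of distributions on $\{s\ne0\}$. If $\phi=0$ and $(\phi_n)_n$ is Cauchy for $\Dc$, the weighted $L^2$ limit of $\phi_n'[\bv]$ must therefore vanish on each plane with $C_\bk\ne0$. This proves closability.

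Clearly $P_2\subset\ker\Lc$. For the converse, note that
\[C_{(\ell,\ell,-2\ell)}=2\ell V_\ell(V_{2\ell}-V_\ell).\]
As observed in~\cite{FCP}, the couplings cannot all vanish: since $V\ne0$ and $V_k\to0$, there is $\ell$ with $V_\ell\ne0$ and $V_{2\ell}\ne V_\ell$. For $\phi\in\ker\Lc$, the previous paragraph applied to this plane gives
\[\phi'(v_1)+\phi'(v_2)=2\phi'\Big(\frac{v_1+v_2}2\Big)\]
in the sense of distributions on $\{v_1\ne v_2\}$. Applying $\partial_{v_1}\partial_{v_2}$, we find $\phi'''=0$.

Finally, let $\mathcal R_m$ be the orthogonal projection onto $P_{m+2}$ followed by $(1+\Lc_m)^{-1}$, and let $\mathcal R:=(1+\Lc)^{-1}$. For $f\in L^2(M)$, the function $\mathcal R_mf$ is the orthogonal projection of $\mathcal Rf$ onto $P_{m+2}$ for the scalar product $\langle\phi\psi\rangle+\Dc(\phi,\psi)$. Polynomials are dense in the form domain by construction, so $\mathcal R_m\to\mathcal R$ strongly. These are nonnegative self-adjoint contractions, so strong convergence is preserved by continuous functions on $[0,1]$. For $\tau>0$, we apply the function $x\mapsto e^{-\tau(1/x-1)}$, extended by $0$ at $x=0$, and obtain the convergence of the semigroups. The case $\tau=0$ is trivial.\qed

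\begin{thebibliography}{99}

\bibitem{Bal} R.~Balescu. Irreversible processes in ionized gases. \emph{Phys. Fluids} 3 (1960), 52--63.

\bibitem{BB} G.~Ben Arous and M.~Brunaud. M\'ethode de Laplace: \'etude variationnelle des fluctuations de diffusions de type ``champ moyen''. \emph{Stochastics} 31 (1990), 79--144.

\bibitem{BD} A.~Bernou and M.~Duerinckx. Uniform-in-time estimates on corrections to mean field for interacting Brownian particles. Preprint, 2024.

\bibitem{BLB} T.~Bodineau and P.~Le Bris. Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas. Preprint, arXiv:2602.16440.

\bibitem{BH} W.~Braun and K.~Hepp. The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles. \emph{Comm. Math. Phys.} 56 (1977), 101--113.

\bibitem{CR} E.~Caglioti and F.~Rousset. Quasi-stationary states for particle systems in the mean-field limit. \emph{J. Stat. Phys.} 129 (2007), 241--263.

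\bibitem{Csi} I.~Csisz\'ar. Sanov property, generalized $I$-projection and a conditional limit theorem. \emph{Ann. Probab.} 12 (1984), 768--793.

\bibitem{Daw} J.~M. Dawson. Thermal relaxation in a one-species, one-dimensional plasma. \emph{Phys. Fluids} 7 (1964), 419--425.

\bibitem{Deg} P.~Degond. Spectral theory of the linearized Vlasov--Poisson equation. \emph{Trans. Amer. Math. Soc.} 294 (1986), 435--453.

\bibitem{DT} F.~Delarue and A.~Tse. Uniform in time weak propagation of chaos on the torus. arXiv:2104.14973.

\bibitem{Due} M.~Duerinckx. On the size of chaos via Glauber calculus in the classical mean-field dynamics. \emph{Comm. Math. Phys.} 382 (2021), 613--653.

\bibitem{DLB} M.~Duerinckx and C.~Le Bihan. Lenard--Balescu thermalization: rigorous derivation from a toy model. Preprint, arXiv:2511.10778.

\bibitem{DSR} M.~Duerinckx and L.~Saint-Raymond. Lenard--Balescu correction to mean-field theory. \emph{Probab. Math. Phys.} 2 (2021), 27--69.

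\bibitem{EF} O.~C. Eldridge and M.~Feix. Numerical experiments with a plasma model. \emph{Phys. Fluids} 6 (1963), 398--406.

\bibitem{EK} S.~N. Ethier and T.~G. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{FBC} J.-B. Fouvry, B.~Bar-Or, and P.-H. Chavanis. Kinetic theory of one-dimensional homogeneous long-range interacting systems sourced by $1/N^2$ effects. \emph{Phys. Rev. E} 100 (2019), 052142.

\bibitem{FCP} J.-B. Fouvry, P.-H. Chavanis, and C.~Pichon. Kinetic theory of one-dimensional homogeneous long-range interacting systems with an arbitrary potential of interaction. \emph{Phys. Rev. E} 102 (2020), 052110.

\bibitem{FR} J.-B. Fouvry and M.~Roule. Kinetic blockings in long-range interacting inhomogeneous systems. arXiv:2306.04613.

\bibitem{KLO} T.~Komorowski, C.~Landim, and S.~Olla. \emph{Fluctuations in Markov Processes}. Springer, 2012.

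\bibitem{Len} A.~Lenard. On Bogoliubov's kinetic equation for a spatially homogeneous plasma. \emph{Ann. Physics} 10 (1960), 390--400.

\bibitem{LO} C.~Liverani and S.~Olla. Toward the Fourier law for a weakly interacting anharmonic crystal. \emph{J. Amer. Math. Soc.} 25 (2012), 555--583.

\bibitem{MM} S.~Mischler and C.~Mouhot. Kac's program in kinetic theory. \emph{Invent. Math.} 193 (2013), 1--147.

\bibitem{OVY} S.~Olla, S.~R.~S. Varadhan, and H.-T. Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. \emph{Comm. Math. Phys.} 155 (1993), 523--560.

\bibitem{RSAF} T.~M. Rocha Filho, A.~E. Santana, M.~A. Amato, and A.~Figueiredo. Scaling of the dynamics of homogeneous states of one-dimensional long-range interacting systems. \emph{Phys. Rev. E} 90 (2014), 032133.

\bibitem{Var} S.~R.~S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. In \emph{Asymptotic Problems in Probability Theory}, Pitman Res. Notes Math. 283, 1993, 75--128.

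\bibitem{YBBDR} Y.~Y. Yamaguchi, J.~Barr\'e, F.~Bouchet, T.~Dauxois, and S.~Ruffo. Stability criteria of the Vlasov equation and quasi-stationary states of the HMF model. \emph{Physica A} 337 (2004), 36--66.

\bibitem{ZS} V.~E. Zakharov and E.~I. Schulman. On additional motion invariants of classical Hamiltonian wave systems. \emph{Physica D} 29 (1988), 283--320.

\end{thebibliography}

\end{document}
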